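\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Sph}{\mathbf{S}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{coralph}[theoremalph]{Corollary}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[equation]{Definition}
\newtheorem{question}[equation]{Question}

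\begin{document}
\title{Arbitrarily long products in the\\ $p$-primary stable homotopy groups of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a prime $p$. Nishida showed that every element of positive degree in the $p$-primary stable homotopy groups of spheres is nilpotent. We show that the ideal formed by these elements is not nilpotent: for every $m$, there is a nonzero product of $m$ elements of positive degree. At $p=2$, any $m$ of Mahowald's classes $\eta_j$ with large and widely spaced indices have nonzero product, although for $m\geq 4$ the corresponding product on the Adams $E_2$-page is zero. The same holds for an analogous family at odd primes. The proof uses Brown--Gitler spectra, a K\"unneth formula for the cohomology of the Steenrod algebra, and finite skeleta of the first connective Morava $K$-theory.
\end{abstract}

\setcounter{tocdepth}{1}
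\tableofcontents

\section{Introduction}
Fix a prime $p$, and write $\pi_\ast\Sph$ for the ring of stable homotopy groups of the $p$-complete sphere. The basic theorem about its multiplication is due to Nishida \cite{Nis}: each element of the ideal $\pi_{>0}\Sph$ is nilpotent. Since this ideal is not finitely generated, Nishida's theorem does not say whether the ideal itself is nilpotent. In other words, is there a number $m$, depending only on $p$, such that every product of $m$ elements of positive degree vanishes?

Table~\ref{tab:products} lists some classical nonzero products. Such examples can often be spread out into periodic families. At $p=3$, Shimomura \cite{Shi} showed that any five members of the family $\{\beta_{1+9s}\}_{s\geq0}$ have nonzero product, while any six have product zero. Davies \cite{Davies} reproved this using topological modular forms and found many other nonzero products of length at most five. In all the examples known to us, the number of factors is bounded in terms of $p$.

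\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|c|c|c|c|}\hline
Prime & $2$ & $3$ & $5$ & $p\geq 7$\\ \hline
Product & $\bar\kappa^5$ & $\beta_1^5$ & $\beta_1^{17}$ & $\beta_1^{p^2-p-1}$\\ \hline
\end{tabular}
\caption{Some long nonzero products. The first is detected by $\mathrm{tmf}$ \cite{Bau}. The others are due to Toda, to Ravenel, and to Lee--Ravenel; see \cite{Rav86,LR}.}
\label{tab:products}
\end{table}

Our first theorem says that no such bound exists.

\begin{theoremalph}\label{main:A}
For every prime $p$ and every $m\geq 1$, there are homogeneous elements $x_1,\dots,x_m\in\pi_{>0}\Sph$ with $x_1\cdots x_m\neq 0$. Such a product exists in degree less than $p^{31p^4m^2}$. In particular, the ideal $\pi_{>0}\Sph$ is not nilpotent.
\end{theoremalph}

The factors can be named. Put $q=2p-2$. For each set $I$ of $p-1$ positive integers, Definition~\ref{def:eta} gives a class
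\[\eta_I\in\pi_{T_I}\Sph,\qquad T_I=q\sum_{i\in I}p^i.\]
At $p=2$ and for large $j$, the class $\eta_{\{j-1\}}$ is a choice of Mahowald's class $\eta_j\in\pi_{2^j}\Sph$ \cite{Mah}.

\begin{theoremalph}\label{main:B}
Let $m\geq 1$.
\begin{enumerate}
\item Let $I_1,\dots,I_m$ be pairwise disjoint sets of $p-1$ positive integers. If any two distinct elements of $\{0\}\cup I_1\cup\dots\cup I_m$ differ by at least $31p^3m$, then
\[\eta_{I_1}\eta_{I_2}\cdots\eta_{I_m}\neq 0.\]
\item Let $p=2$, and let $\eta_j$ denote any class detected by $h_1h_j$. If $j_1$ and all the differences $j_{r+1}-j_r$ are at least $250m$, then
\[\eta_{j_1}\eta_{j_2}\cdots\eta_{j_m}\neq 0.\]
\end{enumerate}
\end{theoremalph}

As $h_1^4=0$, the products in part 2 are hidden in the Adams spectral sequence once $m\geq 4$. Long products are also invisible at any fixed chromatic height, so the height $2$ spectra used in \cite{Davies} cannot detect them. We record this together with what Theorem~\ref{main:B} says about filtrations.

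\begin{coralph}\label{main:C}
The products in part 1 of Theorem~\ref{main:B} have Adams--Novikov filtration at least $m$, and Adams filtration between $m$ and $(2p-1)m$. For fixed $n$ and sufficiently large $m$, they vanish in the $E(n)$-local sphere. At every prime, infinitely many lines of the Adams $E_\infty$-page of $\Sph$ are therefore infinite.
\end{coralph}

The proof is motivated by a classical observation at $p=2$. If there were a Kervaire class $\theta_{j-1}$ of order $2$, then $\eta_j$ could be chosen in the Toda bracket $\langle\eta,2,\theta_{j-1}\rangle$. After coning off $2$ and $\eta$, it would become $v_1\theta_{j-1}$, so the nilpotent factor $h_1$ would be traded for the nonnilpotent factor $v_1$. There is no $\theta_{j-1}$ for large $j$ \cite{HHR}, but we show that $\eta_j$ is still detected by $v_1h_{j-1}^2$ in a small skeleton of the connective Morava $K$-theory $k(1)$.

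In a somewhat larger skeleton, the product is then represented by $v_1^m\prod_r h_{j_r-1}^2$, and the problem is to show that no differential hits this class. We do not know the groups in which such a differential would start. We prove instead that they are tensor products, with one factor for each $j_r$. The relevant differentials form a Bockstein spectral sequence for $v_1$, so the tensor decomposition persists from page to page. This reduces the problem to a single factor, where there is no room for a differential.

The construction of $\eta_I$ follows Mahowald \cite{Mah} and R.~Cohen \cite{Coh}, in the form given by Hunter--Kuhn \cite{HK99}. What we add to it is the choice of weights at odd primes and the computation in $k(1)$. On the $E_2$-page, the nonvanishing of products of widely spaced classes $h_i$ goes back to Mahowald--Tangora \cite{MT} and D.~Davis \cite{Davis}. Our proof of the tensor decomposition is in the spirit of the generic cohomology of Cline--Parshall--Scott--van der Kallen \cite{CPSK}.

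The method has its limits. The factors must lie in very different degrees, so we learn nothing about the powers of a single element; see Question~\ref{question}. We have not tried to optimise the constants.

\subsection*{Outline}
In \S\ref{sec:families}, we construct the classes $\eta_I$ and compute their images in a skeleton of $k(1)$. In \S\ref{sec:kunneth}, which is purely algebraic, we prove the K\"unneth formula for the $E_2$-page. In \S\ref{sec:nonvanishing}, we carry this formula through the Adams spectral sequence and prove the results stated above.

\subsection*{Notation}
Spectra are completed at $p$, and $q=2p-2$. We write $H$ for the mod $p$ Eilenberg--Mac\,Lane spectrum, $A$ for the Steenrod algebra, and $\doteq$ for equality up to a unit. The Adams $E_2$-page of $X$ is $\Ext^{s,t}(X)$, and $\Ext^{s,t}=\Ext^{s,t}(\Sph)$. The class $\alpha\in\pi_{q-1}\Sph$ is $\eta$ if $p=2$ and $\alpha_1$ otherwise. For $i\geq 1$, we have the usual nonzero class
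\[b_{i-1}\in\Ext^{2,qp^i},\]
which at $p=2$ means $h_i^2$; see \cite{Ada,Liu}.

An element $x\in\pi_{t-s}X$ is \emph{represented} by $z\in\Ext^{s,t}(X)$ if $x$ has Adams filtration at least $s$, the class $z$ is a permanent cycle, and the two have the same image in $E_\infty^{s,t}$. It is \emph{detected} by $z$ if this image is also nonzero.

We use the filtered model of the Adams spectral sequence familiar from synthetic spectra; see \cite{Lev,GIKR,Pst}. For $X$ connective and of finite type, put
\[F^tX=\Tot\,\tau_{\geq t}(H^{\otimes\bullet+1}\otimes X),\qquad \gr^tX=F^tX/F^{t+1}X.\]
This is a lax symmetric monoidal functor to filtered spectra, and $F^0X=X$. The graded spectrum $\gr^\ast X$ is the totalisation of the cosimplicial cobar construction on $H_\ast X$. Thus $\gr^0\Sph=H$ and $\pi_n\gr^tX=\Ext^{t-n,t}(X)$. If $x\in\pi_nX$ lifts to $F^tX$, then $x$ is represented by the image of the lift in $\gr^tX$.

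\section{Mahowaldean families and their symbols}\label{sec:families}
In this section we construct the factors of our products, and compute the one invariant of them that we need.

Write $k=k(1)$. This is a ring spectrum with $\pi_\ast k=\F_p[v_1]$ and $H^\ast k=A/AQ_1$; we do not need it to be commutative. Its Adams $E_2$-page is $\F_p[v]$, with $v\in\Ext^{1,q+1}(k)$. Choose a minimal cell structure on $k$, so that the $n$-skeleton $k^{(n)}$ has homology $H_{\leq n}k$. Then $k^{(0)}=\Sph$, and
\begin{equation}\label{eq:skeleta}
\Ext^{s,t}(k^{(n)})\cong\Ext^{s,t}(k)\qquad\text{if } t\leq n \text{ or } t-s<n.
\end{equation}
By cellular approximation, the multiplication restricts to maps $k^{(n)}\otimes k^{(n')}\to k^{(n+n')}$ preserving the unit.

\begin{mydef}
An element $x\in\pi_T\Sph$ has \emph{symbol} $z\in\Ext^{q,T}$ if its image in $\pi_Tk^{(q+1)}$ is represented by $vz$.
\end{mydef}

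Let $D_w$ be the weight $w$ summand of the free $\E_2$-algebra on $\Sph^{q-1}$. Equivalently, it is the $w$th Snaith summand of $\Omega^2S^{q+1}$. By \cite[Ch.III]{CLM},
\[\bigoplus_{w\geq0} H_\ast D_w=\begin{cases}\F_2[x_0,x_1,\dots] & p=2,\\ \Lambda[x_0,x_1,\dots]\otimes\F_p[y_1,y_2,\dots] & p \text{ odd.}\end{cases}\]
Here $x_i$ is obtained from $x_{i-1}$ by the top Dyer--Lashof operation, and $y_i=\beta x_i$. At $p=2$ we set $y_i=x_{i-1}^2$. Both $x_i$ and $y_i$ have weight $p^i$, and their degrees are $qp^i-1$ and $qp^i-2$.

\begin{lemma}\label{lm:f}
There are maps $f\colon D_w\to F^{qw}\Sph$ whose $H$-linear extensions $H\otimes D_w\to\gr^{qw}\Sph$ induce a ring map $f_\ast\colon\bigoplus_w H_\ast D_w\to\Ext^{\ast,\ast}$ with $f_\ast(y_i)\doteq b_{i-1}$.
\end{lemma}

\begin{proof}
The spectra $F^{qw}\Sph$ form an $\E_\infty$-ring graded by $w$. As $\alpha$ has Adams filtration $1$, it lifts to a map $\Sph^{q-1}\to F^q\Sph$. Let $f$ be the extension of this lift to a map of graded $\E_2$-algebras. Then $f_\ast$ comes from a map of $\E_2$-algebras over $H$, so it preserves products and power operations.

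The power operations of $\gr^\ast\Sph$ are those of the cosimplicial commutative algebra $A_\ast^{\otimes\bullet}$, that is, the algebraic Steenrod operations on $\Ext^{\ast,\ast}$. For odd $p$, the operations taking $x_{i-1}$ to $x_i$ and $y_i$ thus become unit multiples of
\[P^0\colon\Ext^{1,t}\to\Ext^{1,pt},\qquad \beta P^0\colon\Ext^{1,t}\to\Ext^{2,pt}.\]
We have $f_\ast(x_0)\doteq h_0$, and $P^0h_{i-1}=h_i$ and $\beta P^0h_{i-1}\doteq b_{i-1}$ by \cite[\S11]{May}. Hence $f_\ast(x_i)\doteq h_i$ and $f_\ast(y_i)\doteq b_{i-1}$. For $p=2$, we have $f_\ast(x_0)=h_1$ and $Sq^0h_i=h_{i+1}$, so $f_\ast(y_i)=h_i^2$.
\end{proof}

To map into $D_w$, we use the identification of its Spanier--Whitehead dual $D_w^\vee$ with a dual Brown--Gitler spectrum.

\begin{theorem}[Brown--Peterson, R.~Cohen, Hunter--Kuhn]\label{th:BG}
Let $w$ be a positive multiple of $p$, and let $n=2w/p$. Then $\Sigma^{qw}D_w^\vee$ is the dual Brown--Gitler spectrum $T(n)$. In particular, for every pointed space $Z$, each class in $\widetilde H_n(Z)$ is the image of a generator of $H_n(\Sigma^{qw}D_w^\vee)\cong\F_p$ under some map $\Sigma^{qw}D_w^\vee\to\Sigma^\infty Z$.
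\end{theorem}

The identification is proved in \cite{BP} for $p=2$, and in \cite{HK00}, completing \cite{Coh}, for odd $p$. It is usually stated for the summands of $\Omega^2S^3$, which agree with ours up to suspension \cite{CMM}. The last sentence is the Brown--Gitler property of $T(n)$; see \cite{GLM,HK00}.

Put $B=\Sigma^\infty B\Sigma_p$. Its cohomology is one-dimensional in degrees $jq-1$ and $jq$ for $j\geq1$, and zero otherwise, and the Bockstein connects these two groups. We write $c^{j(p-1)}$ for the generator in degree $jq$, where $c\in H^2(B\Z/p)$ is the first Chern class. The Kahn--Priddy map $\lambda\colon B\to\Sph$ \cite{KP} restricts to a unit multiple of $\alpha$ on the bottom cell.

\begin{mydef}\label{def:eta}
Let $I$ be a set of $p-1$ positive integers. Put $w=\sum_{i\in I}p^i$ and $T_I=qw$. As $n=2w/p$ is divisible by $q$, Theorem~\ref{th:BG} lets us choose a map $\gamma\colon\Sigma^{T_I}D_w^\vee\to B$ which is nonzero on $H_n$. Let $u\colon\Sph^{T_I}\to D_w$ be dual to $\lambda\gamma$. Define $\eta_I$ to be the composite
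\[\Sph^{T_I}\xrightarrow{u}D_w\xrightarrow{f}F^{T_I}\Sph\to\Sph.\]
\end{mydef}

\begin{prop}\label{pr:symbol}
The class $\eta_I$ has symbol a unit multiple of $b_I=\prod_{i\in I}b_{i-1}$.
\end{prop}

\begin{proof}
Write $T=T_I$, $D=D_w$, $X=\Sigma^TD^\vee$, and $Y_0=k^{(q+1)}$.

\emph{Step 1: the homology of $D$.} The group $H^\sigma X=H_{T-\sigma}D$ vanishes for $\sigma\leq0$. We claim that for $\sigma=q$ it is spanned by $y_I=\prod_{i\in I}y_i$. For $p=2$, the only product of two generators of total weight $2^i$ is $x_{i-1}^2$. For odd $p$, the number of factors in a monomial of weight $w$ is congruent to $w$, hence to $0$, modulo $p-1$. In degree $T-q$, a monomial therefore consists either of $p-1$ classes $y_i$, or of $2p-2$ distinct classes $x_i$. Uniqueness of the base $p$ expansion of $w$ rules out the second case and leaves only $y_I$ in the first.

\emph{Step 2: $\gamma^\ast(c^{p-1})\doteq y_I$.} Some Steenrod operation takes $c^{p-1}$ to a unit multiple of $c^{n/2}$. For $p=2$ this is iterated squaring. For odd $p$, the coefficient of $\prod_{i\in I}\xi_{i-1}$ in the Milnor coaction $(\sum_j c^{p^j}\otimes\xi_j)^{p-1}$ is $(p-1)!\,c^{n/2}$. As $\gamma^\ast(c^{n/2})\neq0$, it follows that $\gamma^\ast(c^{p-1})\neq0$. Now apply Step 1.

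\emph{Step 3: the image of $\lambda$.} Put $K=F^0Y_0/F^{q+2}Y_0$. By \eqref{eq:skeleta}, this equals $F^0k/F^{q+2}k=\tau_{\leq q}k$, and its only nonzero graded pieces form the cofibre sequence
\[\gr^{q+1}Y_0=\Sigma^qH\longrightarrow K\xrightarrow{\ \iota\ }H=\gr^0Y_0.\]
We have $Q_1\iota=0$, since $H^{q+1}K\to H^{q+1}k$ is injective. For spectra $Z$ with $H^{-1}Z=H^0Z=0$, such as $B$ and $X$, this sequence gives a natural isomorphism $H^qZ\cong K^0Z$.

The image of $\lambda$ in $K^0B$ is nonzero. Otherwise the unit $\Sph\to K$ would extend over the cofibre of $\lambda$, and the bottom cohomology class $a$ of this cofibre would satisfy $Q_1a=0$. But $\beta a=0$, so $Q_1a=\pm\beta P^1a$, where $P^1$ means $Sq^2$ if $p=2$. This is nonzero, because $P^1$ detects $\alpha$ and $\beta$ is injective on $H^{q-1}B$.

So $\lambda$ corresponds to a unit multiple of $c^{p-1}$. By Step 2, the image of $u$ in $K_TD=K^0X$ corresponds to a unit multiple of $y_I$.

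\emph{Step 4: conclusion.} As $H_TD=0$, the image of $u$ in $\pi_T(Y_0\otimes D)$ lifts to $\pi_T(F^{q+1}Y_0\otimes D)$. By Step 3, the lift maps to a unit multiple of $v\otimes y_I$ in $\pi_T(\gr^{q+1}Y_0\otimes D)$. Now apply
\[F^{q+1}Y_0\otimes D\xrightarrow{1\otimes f}F^{q+1}Y_0\otimes F^T\Sph\longrightarrow F^{T+q+1}Y_0.\]
The result is a lift of the image of $\eta_I$ in $\pi_TY_0$. The pairing on graded pieces is $H$-bilinear, so this lift maps to a unit multiple of $v\cdot f_\ast(y_I)$ in $\gr^{T+q+1}Y_0$. Finally, $f_\ast(y_I)\doteq b_I$ by Lemma~\ref{lm:f}.
\end{proof}

\section{A K\"unneth formula for the Adams \texorpdfstring{$E_2$}{E2}-page}\label{sec:kunneth}
We now describe the $E_2$-page, in bounded filtration, near an internal degree which is highly divisible by $p$.

\begin{prop}\label{pr:kunneth}
Let $n\geq1$ and $a\geq0$, and let $T$ be a positive multiple of $2p^{a+3p^2n}$. For $-n\leq t<p^a$, the multiplication map
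\[\Ext^{\ast,t}\otimes\Ext^{\ast,T}\longrightarrow\Ext^{\ast,t+T}\]
is bijective in cohomological degrees at most $n$.
\end{prop}

The idea is to remove one base $p$ digit of the internal degree at a time, by passing to the quotient by a Frobenius kernel. This introduces coefficients, and we have to control how they grow.

Let $P=\F_p[\xi_1,\xi_2,\dots]$ be the Hopf algebra with $\Delta\xi_r=\sum_i\xi_{r-i}^{p^i}\otimes\xi_i$, where $\xi_0=1$. Give $\xi_r$ the \emph{weight} $p^r-1$. For $p=2$ this is $A_\ast$. For odd $p$ it is the polynomial part of $A_\ast$, with degrees halved. We regard graded $P$-comodules as representations of the group scheme $G=\Spec P$, and write $H^s(M)_w$ for the weight $w$ part of the cohomology of $M$. We write $M\langle c\rangle$ for $M$ with its weights raised by $c$. The Frobenius $\varphi$ of $P$ gives a twist $\Phi M$ of each comodule, with weights multiplied by $p$, as well as maps $\varphi\colon H^\ast(\F_p)_w\to H^\ast(\F_p)_{pw}$.

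Let $G_1=\Spec P/(\xi_1^p,\xi_2^p,\dots)$ be the Frobenius kernel. The Hochschild--Serre spectral sequence
\begin{equation}\label{eq:HS}
H^i(G/G_1;H^j(G_1;M))\Longrightarrow H^{i+j}(M)
\end{equation}
is a module over $H^\ast(G/G_1;\F_p)$. Frobenius identifies $G/G_1$ with $G$, so
\begin{equation}\label{eq:untwist}
H^i(G/G_1;(\Phi M')\langle\rho\rangle)_{\rho+pw}=H^i(M')_w,
\end{equation}
and the left-hand cohomology vanishes in weights not congruent to $\rho$ modulo $p$.

Let $U\subset P$ be the left subcomodule spanned by $\xi_0,\xi_1,\dots$, and put $V=U/\F_p\xi_0$. The coproduct formula shows that
\begin{equation}\label{eq:V}
V\cong(\Phi U)\langle p-1\rangle.
\end{equation}
We apply to these comodules the strict polynomial functors over $\F_p$ of \cite{FS}, extended to infinite-dimensional spaces by filtered colimits. If $L$ is homogeneous of degree $d$, with Frobenius twist $L^{(1)}$, then
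\[L(M\langle c\rangle)=L(M)\langle cd\rangle,\qquad L(\Phi M)=\Phi L(M)=L^{(1)}(M).\]
Such a functor has a finite composition series.

\begin{mydef}
A comodule is \emph{basic of type $(c,d)$} if it is isomorphic to $L(U)\langle c\rangle$, where $c\geq0$ and $L$ is a simple strict polynomial functor of degree $d\geq0$.
\end{mydef}

\begin{lemma}\label{lm:step}
Let $M$ be basic of type $(c,d)$, and let $j\geq0$. Then $H^j(G_1;M)$ has a finite filtration by subcomodules with quotients $(\Phi M')\langle\rho\rangle$, where $0\leq\rho<p$ and $M'$ is basic of a type $(c',d')$ such that
\begin{enumerate}
\item $d'\leq d+pj$, and $d'<d$ if $j=0<d$;
\item $c\leq\rho+pc'\leq c+(p-1)d'$, so in particular $c'\leq\max(c,d')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $M=L(U)\langle c\rangle$. By Steinberg's tensor product theorem \cite[II.3.17]{Jan}, we have $L=L_0\otimes L_1^{(1)}$, where $L_0$ and $L_1$ are simple and the highest weight of $L_0$ is a $p$-restricted partition. Their degrees satisfy $d=d_0+pd_1$. As $G_1$ acts trivially on Frobenius twists,
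\[H^j(G_1;M)=H^j(G_1;L_0(U))\otimes(\Phi L_1(U))\langle c\rangle.\]

Use the basis $\xi_r$ to write $U=\F_p\xi_0\oplus V$ as a vector space. As $G$ fixes $\xi_0$, it acts on $U$ through $R\rtimes\GL(V)$, where $R=\Hom(V,\F_p\xi_0)$ is the vector group with coordinate ring $\Sym(V)$. Modulo $p$th powers, the coaction takes $\xi_r$ to $\xi_r\otimes\xi_0+1\otimes\xi_r$ for $r\geq1$. Hence $G_1$ maps isomorphically onto the Frobenius kernel $R_1$ of $R$. The action of $G$ on $H^j(G_1;L_0(U))$ is therefore restricted from the action of $R\rtimes\GL(V)$ on $H^j(R_1;L_0(U))$. To stay among groups of finite type, one may run this argument with $\xi_1,\dots,\xi_r$ only and take the colimit over $r$.

The cobar complex computing $H^\ast(R_1;L_0(\F_p\oplus V))$ is a complex of direct sums of strict polynomial functors of $V$. Thus
\[H^j(R_1;L_0(U))=\bigoplus_e K_e(V),\]
with $K_e$ homogeneous of degree $e$. The scalars in $\GL(V)$ act with positive degrees on the augmentation ideal of $\Sym(V)$. So $R$ preserves the increasing filtration by $e$ and acts trivially on its quotients.

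The ring $H^\ast(R_1;\F_p)$ is $\Sym(V)$ if $p=2$, and $\Lambda(V)\otimes\Sym(V^{(1)})$ if $p$ is odd, with $V$ in cohomological degree $1$ and $V^{(1)}$ in degree $2$ \cite[I.4.27]{Jan}. Hence $H^j(R_1;\F_p)$ has polynomial degree at most $pj$. Filtering $L_0(U)$ by its degree in $V$ shows that $K_e=0$ for $e>d_0+pj$.

We claim that also $K_{d_0}=0$ if $j=0<d_0$. This is a subfunctor of $L_0$, so otherwise it equals $L_0$. The matrix units $E_{0r}\colon\xi_r\mapsto\xi_0$ in the Lie algebra of $R$ would then annihilate $L_0(V)\subset L_0(U)$. The opposite matrix units $E_{r0}$ annihilate $L_0(V)$ as well, and so does $E_{00}$, since $L_0(V)$ has degree zero in $\xi_0$. Hence $E_{rr}=E_{00}-[E_{0r},E_{r0}]$ would annihilate $L_0(V)$ for every $r$. All torus weights of $L_0$ would then be divisible by $p$. This is impossible, as the last nonzero part of a $p$-restricted partition is less than $p$.

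By \eqref{eq:V}, we conclude that $H^j(G_1;M)$ has a finite filtration with quotients
\[\big(\Phi(K_e\otimes L_1)(U)\big)\langle c+(p-1)e\rangle.\]
Refine it using a composition series of $K_e\otimes L_1$, and write $c+(p-1)e=\rho+pc'$ and $d'=e+d_1$. Part 2 and the inequality $d'\leq d+pj$ follow. Finally, suppose $j=0<d$. If $d_0>0$, then $e<d_0$. If $d_0=0$, then $e=0$ and $d'=d/p$. In both cases $d'<d$.
\end{proof}

\begin{lemma}\label{lm:vanishing}
Let $M$ be basic of type $(c,d)$ with $c>0$, and let $s\geq0$. Put
\[\Psi(c,d,s)=\max(c,d)+d+(2p+1)s.\]
If $w$ is divisible by $p^{\Psi(c,d,s)}$, then $H^s(M)_w=0$.
\end{lemma}

\begin{proof}
We use induction on the positive integer $\Psi(c,d,s)$. By \eqref{eq:HS} and \eqref{eq:untwist}, it suffices to show that $H^{s-j}(M')_{w/p}=0$ for $0\leq j\leq s$ and each $M'$ occurring in Lemma~\ref{lm:step} with $\rho=0$. Such an $M'$ has $pc'\geq c>0$. It therefore suffices to check that $\Psi(c',d',s-j)<\Psi(c,d,s)$.

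Each of the first two summands of $\Psi$ increases by at most $pj$, while the third decreases by $(2p+1)j$. This settles the case $j>0$. If $j=0<d$, the second summand strictly decreases. If $j=0=d$, then $d'=0$ and $c'=c/p$, so the first summand strictly decreases.
\end{proof}

Call a map of graded vector spaces an \emph{$s$-equivalence} if it is bijective in degrees at most $s$ and injective in degree $s+1$. We use two elementary properties. By the five lemma, a map of short exact sequences of cochain complexes which induces $s$-equivalences on the cohomology of the outer terms also does so on the middle term. Also, a map of cochain complexes which is itself an $s$-equivalence induces one on cohomology. Hence a map of first quadrant cohomological spectral sequences which is an $s$-equivalence on $E_2$, for the total degree, is an $s$-equivalence on abutments.

\begin{lemma}\label{lm:kunnethP}
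Let $M$ be basic of type $(c,d)$ with $c,d\leq n$. Let $a,s\geq0$, and let $w$ be a positive multiple of $p^{2pn+2p^2s}$. For $-n\leq t<p^a$, the map
\[\mu\colon H^\ast(M)_t\otimes H^\ast(\F_p)_w\to H^\ast(M)_{t+p^aw},\qquad x\otimes y\mapsto x\cdot\varphi^a(y),\]
is an $s$-equivalence.
\end{lemma}

\begin{proof}
If $t<0$, the source is zero. The target is $H^\ast(M\langle-t\rangle)_{p^aw}$, and this vanishes in degrees at most $s$ by Lemma~\ref{lm:vanishing}, since
\[\Psi(c-t,d,s)\leq3n+(2p+1)s\leq2pn+2p^2s.\]
For $t\geq0$, we use induction on $a$, allowing $M$, $n$, and $s$ to vary.

Let $a=0$, so that $t=0$. The weight zero part $M_0$ is a trivial subcomodule, and $\mu$ is the map $H^\ast(M_0)_w\to H^\ast(M)_w$. We must show that $H^\ast(M/M_0)_w$ vanishes in degrees at most $s$. If $c>0$, then $M/M_0=M$. If $c=0$, filter $M=L(U)$ by its degree $e$ in $V$. The piece with $e=0$ is $M_0$. By \eqref{eq:V}, the piece of degree $e$, for $1\leq e\leq d$, is filtered by basic comodules of type $((p-1)e,pe)$. In both cases, $M/M_0$ has a finite filtration by basic comodules of types $(c',d')$ with $0<c'\leq pn$ and $d'\leq pn$. As $\Psi(c',d',s)\leq2pn+2p^2s$, Lemma~\ref{lm:vanishing} applies.

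Now let $a>0$. The classes $\varphi^a(y)$ are inflated from $G/G_1$, so multiplication by them acts on \eqref{eq:HS}. This gives a map of spectral sequences converging to $\mu$. Its source is the weight $t$ part of \eqref{eq:HS} tensored with $H^\ast(\F_p)_w$, and its target is the weight $t+p^aw$ part.

Consider row $j\leq s$ of the $E_2$-page, filtered as in Lemma~\ref{lm:step}. Only quotients with $\rho\equiv t$ modulo $p$ contribute. By \eqref{eq:untwist}, the map on such a quotient is the map $\mu$ for $M'$, with $a-1$ in place of $a$ and $(t-\rho)/p\geq0$ in place of $t$. We have $c',d'\leq n+pj$, and
\[2p(n+pj)+2p^2(s-j)=2pn+2p^2s.\]
By induction, the map on row $j$ is an $(s-j)$-equivalence. In row $s+1$, the source vanishes in total degree $s+1$, because $H^0(\F_p)_w=0$. So we have an $s$-equivalence on $E_2$, and hence on abutments.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:kunneth}]
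Put $w=T/2^a$ if $p=2$, and $w=T/(2p^a)$ if $p$ is odd. Then $w$ is divisible by $p^{2pn+2p^2n}$. We claim that
\begin{equation}\label{eq:mu}
\Ext^{\ast,t}\otimes H^\ast(\F_p)_w\to\Ext^{\ast,t+T},\qquad x\otimes y\mapsto x\cdot\varphi^a(y),
\end{equation}
is an $n$-equivalence. For $p=2$, this is Lemma~\ref{lm:kunnethP} with $M=\F_2$. For odd $p$, use the Cartan--Eilenberg spectral sequence of $P\subset A_\ast$ \cite[Th.4.4.3]{Rav86}. It is a module over $H^\ast(\F_p)$, and takes the form
\[H^i(\Sym^j(U))_r\Longrightarrow\Ext^{i+j,2r+j}.\]
In row $j\leq n$, the relevant weight is $r=(t-j)/2$, and both sides vanish if this is not an integer. Otherwise $-n\leq r<p^a$, so Lemma~\ref{lm:kunnethP} applies to each composition factor of $\Sym^j$. Row $n+1$ is treated as in the previous proof. This proves the claim.

The case $t=0$ identifies $H^\ast(\F_p)_w$ with $\Ext^{\ast,T}$ in degrees at most $n$. Under this identification, \eqref{eq:mu} is the multiplication map.
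\end{proof}

\section{Nonvanishing of long products}\label{sec:nonvanishing}
It remains to deal with Adams differentials. Fix $m\geq1$, and put
\[g=31p^3m,\qquad N=2m(q+1),\qquad Y=k^{(N)},\qquad Y'=k^{(2N)}.\]
Call a positive integer \emph{deep} if it is divisible by $2p^g$. Sums of deep integers are deep.

\begin{lemma}\label{lm:window}
Let $T$ be deep and let $0\leq r\leq2N$. For $-2pm\leq t\leq N$, the map
\[\Ext^{\ast,t}(k^{(r)})\otimes\Ext^{\ast,T}\to\Ext^{\ast,t+T}(k^{(r)})\]
is bijective in cohomological degrees at most $2pm$.
\end{lemma}

\begin{proof}
Take $n=10pm$ and $a=4pm$, so that $a+3p^2n\leq g$. The comodule $H_\ast k^{(r)}$ has a finite filtration whose quotients are copies of $\F_p$ in degrees $d$ with $0\leq d\leq2N$. We have $-n\leq t-d<p^a$. By Proposition~\ref{pr:kunneth}, the map is an $(n-1)$-equivalence for each quotient, and hence for $H_\ast k^{(r)}$.
\end{proof}

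For deep $T$, write
\[\cE_T=\bigoplus_{\sigma\leq mq}\Ext^{\sigma,T},\]
graded by $\sigma$. The \emph{window} at $T$ is the set of bidegrees
\[(s,t)=(\sigma+e,\;T+e(q+1)),\qquad 0\leq\sigma\leq mq,\quad 0\leq e\leq2m.\]
We call $e$ the \emph{row}. The window lies in the rectangle $s\leq2pm$, $T-2pm\leq t\leq T+N$. By Lemma~\ref{lm:window} and \eqref{eq:skeleta}, the $E_2$-pages of $Y$ and $Y'$ both agree with $\F_p[v]\otimes\Ext^{\ast,T}$ in this rectangle. In particular, row $e$ of the window is $v^e\cE_T$.

Any differential with target in the window has its source in the rectangle. So if it is nonzero, it is
\[\delta_l=d_{l(q+1)+1}\colon\quad(\sigma,e)\longmapsto(\sigma+lq+1,\;e+l)\]
for some $l\geq1$, and its source lies in the window. Moreover, if $\delta_l$ goes from a given bidegree into the window, then each shorter differential from that bidegree lands either in the window or in a zero group.

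We therefore get a spectral sequence $W(T)$ by restricting the Adams spectral sequence of $Y$ to the window and discarding the differentials which leave it. Explicitly, an element is an \emph{$l$-cycle} if it survives those of $\delta_1,\dots,\delta_{l-1}$ whose target bidegree lies in the window. It is an \emph{$l$-boundary} if it is killed by $\delta_1,\dots,\delta_{l-1}$. The boundaries of $W(T)$ are exactly the Adams boundaries lying in the window.

The inclusion $Y\to Y'$ is an isomorphism on $E_2$ in the window, so it identifies $W(T)$ with the corresponding spectral sequence for $Y'$. The map $Y\otimes Y\to Y'$ induces a pairing of Adams spectral sequences \cite[Th.2.3.3]{Rav86}, and hence pairings
\begin{equation}\label{eq:pairing}
W(T)\otimes W(T')\to W(T+T'),\qquad v^ex\otimes v^{e'}x'\mapsto v^{e+e'}xx',
\end{equation}
where products outside the window are set to zero. The Leibniz rule holds in $W$. Indeed, if the target bidegree of $\delta_l$ on a product lies in the window, then the same is true for each factor, and the usual Leibniz rule applies. Otherwise, both sides are zero. By \eqref{eq:skeleta}, the class $v$ is a permanent cycle for $Y$, so the same reasoning shows that the differentials of $W(T)$ are $v$-linear.

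The next lemma extracts a singly graded Bockstein spectral sequence from $W(T)$.

\begin{lemma}\label{lm:bockstein}
For deep $T$, there are graded subspaces
\[0=B_1\subseteq\dots\subseteq B_{m+1}\subseteq Z_{m+1}\subseteq\dots\subseteq Z_1=\cE_T\]
with the following properties, where $1\leq l\leq m+1$.
\begin{enumerate}
\item The $l$-cycles in row $e$ are $v^eZ_l$, provided $e+l\leq2m+1$.
\item The $l$-boundaries in row $e$ are $v^eB_{\min(l,e+1)}$.
\item For $l\leq m$, the formula $\delta_lx=v^l\partial_lx$ defines a differential $\partial_l$ of degree $lq+1$ on $C_l(T)=Z_l/B_l$, with cohomology $C_{l+1}(T)$.
\item For deep $T'$, multiplication induces maps $C_l(T)\otimes C_l(T')\to C_l(T+T')$, and these are chain maps for $l\leq m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts 1 and 2 hold for $l=1$. Suppose they hold for some $l\leq m$. Then the formula in part 3 defines a map $\partial_l\colon Z_l\to\cE_T/B_l$. Let $Z_{l+1}$ be its kernel and $B_{l+1}/B_l$ its image. If $e+l\leq2m$, then the $l$-cycles in row $e$ are $v^eZ_l$, the $l$-boundaries in row $e+l$ are $v^{e+l}B_l$, and
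\[\delta_l(v^ex)=v^{e+l}\partial_lx.\]
Rows below $l$ receive no $\delta_l$. This proves parts 1 and 2 for $l+1$.

Boundaries are cycles, so parts 1 and 2 in row $m$ give $B_{m+1}\subseteq Z_{m+1}$. Part 3 follows. For part 4, apply \eqref{eq:pairing} to two elements of row $0$ to obtain $Z_lZ_l\subseteq Z_l$ and the Leibniz rule. Apply it to an element of row $m$ and an element of row $0$ to obtain $B_lZ_l\subseteq B_l$ and $Z_lB_l\subseteq B_l$.
\end{proof}

We can now prove a general criterion for a product to be nonzero.

\begin{prop}\label{pr:detection}
Let $T_1,\dots,T_m$ be deep, with sum $T$, and suppose that multiplication
\[\cE_{T_1}\otimes\dots\otimes\cE_{T_m}\to\cE_T\]
is bijective in degrees at most $mq$. If each $x_r\in\pi_{T_r}\Sph$ has a nonzero symbol $z_r$, then the image of $x_1\cdots x_m$ in $\pi_TY$ is detected by $v^mz_1\cdots z_m$. In particular, $x_1\cdots x_m\neq0$.
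\end{prop}

\begin{proof}
The multiplication $(k^{(q+1)})^{\otimes m}\to k^{(m(q+1))}\to Y$ shows that the image of the product is represented by $v^mz_1\cdots z_m$. This class lies in row $m$ of the window, which only $\delta_1,\dots,\delta_m$ can reach. By part 2 of Lemma~\ref{lm:bockstein}, we must show that $z_1\cdots z_m\notin B_{m+1}$.

Consider the multiplication maps
\[\mu_l\colon C_l(T_1)\otimes\dots\otimes C_l(T_m)\to C_l(T),\qquad 1\leq l\leq m+1.\]
For $l\leq m$ these are chain maps, and the K\"unneth theorem over $\F_p$ identifies $\mu_{l+1}$ with the map induced by $\mu_l$ on cohomology. We claim that $\mu_l$ is injective in degrees at most $mq$, and surjective in degrees at most $mq-lq-1$. For $l=1$, this follows from the hypothesis. Assume it for some $l\leq m$.

Let $x$ be a cycle of degree at most $mq$ with $\mu_lx=\partial_ly'$. Then $y'$ has degree at most $mq-lq-1$, so $y'=\mu_ly$ for some $y$. Injectivity gives $x=\partial_ly$. Hence $\mu_{l+1}$ is injective in the required range. Next, let $x'$ be a cycle of degree at most $mq-lq-1$, and write $x'=\mu_lx$. Then $\mu_l\partial_lx=0$, so $\partial_lx=0$ by injectivity. Hence $\mu_{l+1}$ is surjective in the required range. This proves the claim.

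Each $vz_r$ is a permanent cycle, so $z_r\in Z_{m+1}$ by part 1 of Lemma~\ref{lm:bockstein}. Every $\partial_l$ has degree greater than $q$, so $B_{m+1}$ is zero in degree $q$. Thus $z_r$ is nonzero in $C_{m+1}(T_r)$. The tensor $z_1\otimes\dots\otimes z_m$ is then nonzero and has degree $mq$, so its image under $\mu_{m+1}$ is nonzero.
\end{proof}

At $p=2$, we also need to compare Definition~\ref{def:eta} with the usual description of Mahowald's family.

\begin{lemma}\label{lm:mahowald}
Let $p=2$ and $j>g$. Then $\eta_{\{j-1\}}$ is detected by $h_1h_j$, and every class detected by $h_1h_j$ has symbol $h_{j-1}^2$.
\end{lemma}

\begin{proof}
The integer $T=2^j$ is deep. By Proposition~\ref{pr:symbol}, the image of $\eta_{\{j-1\}}$ in $k^{(3)}$ is represented by $vh_{j-1}^2$. Lemma~\ref{lm:window} shows that this class is nonzero, and that the groups $\Ext^{0,T+1}(k^{(3)})$ and $\Ext^{1,T+2}(k^{(3)})$ which could hit it vanish. So $\eta_{\{j-1\}}$ has Adams filtration at most $3$.

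In internal degrees $t\leq3$, a basis of $\Ext^{\ast,\ast}$ is $1,h_0,h_0^2,h_0^3,h_1$. By Lemma~\ref{lm:window} for the sphere, the only nonzero class of filtration at most $3$ in the $T$-stem is therefore $h_1h_j$, which must detect $\eta_{\{j-1\}}$. Any other class detected by $h_1h_j$ differs from $\eta_{\{j-1\}}$ by an element of filtration at least $4$, and so has the same symbol.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:B}]
For part 1, put $J=I_1\cup\dots\cup I_m$. For every nonempty subset $I\subseteq J$, the integer $T_I=q\sum_{i\in I}p^i$ is deep. We claim that
\begin{equation}\label{eq:sites}
\bigotimes_{i\in I}\Ext^{\ast,qp^i}\to\Ext^{\ast,T_I}
\end{equation}
is bijective in degrees at most $mq$. This is clear if $I$ has one element. Otherwise, let $i$ be the largest element of $I$. The remaining elements are at most $i-g$, so $T_{I\setminus\{i\}}<p^{i-g+2}$. With $a=i-g+2$ and $n=mq$, we have $a+3p^2n\leq i$. Proposition~\ref{pr:kunneth}, for $t=T_{I\setminus\{i\}}$ and $T=qp^i$, then proves the claim by induction.

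Applying \eqref{eq:sites} to $I_r$ shows that $b_{I_r}\neq0$. So $\eta_{I_r}$ has a nonzero symbol, by Proposition~\ref{pr:symbol}. Applying \eqref{eq:sites} to $J$ and to all the $I_r$ shows that $\bigotimes_r\cE_{T_{I_r}}\to\cE_{T_J}$ is bijective in degrees at most $mq$. Part 1 now follows from Proposition~\ref{pr:detection}.

For part 2, we have $g=248m$, so the sets $I_r=\{j_r-1\}$ satisfy the hypothesis of part 1. By Lemma~\ref{lm:mahowald}, each $\eta_{j_r}$ has symbol $b_{I_r}$, and the same argument applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:A}]
Apply Theorem~\ref{main:B} to any partition of $\{g,2g,\dots,(p-1)mg\}$ into $m$ sets of size $p-1$. The degree of the product is less than $p^{(p-1)mg+2}\leq p^{31p^4m^2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main:C}]
Elements of positive degree have positive Adams and Adams--Novikov filtration, which gives the lower bounds. By Proposition~\ref{pr:detection}, the image of the product in $Y$ has Adams filtration exactly $m(q+1)=(2p-1)m$, which gives the upper bound. For each $m$, these products occur in infinitely many stems. So $E_\infty^{s,\ast}$ is infinite for some $s$ with $m\leq s\leq(2p-1)m$.

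By a theorem of Hopkins--Ravenel, Morava $E$-theory $E_n$ is descendable over the $E(n)$-local sphere; see \cite[Ch.8]{Rav92} and \cite{Mat}. This means that every sufficiently long composite of maps of $E(n)$-local spectra vanishes, provided each map becomes null after tensoring with $E_n$. Elements of $\pi_{>0}\Sph$ have this property, since they are torsion and $\pi_\ast E_n$ is torsion-free.
\end{proof}

Theorem~\ref{main:A} would also follow from a positive answer to either part of the question below. The arguments of this article decide neither.

\begin{question}\label{question}
At a fixed prime, does $\pi_{>0}\Sph$ contain elements of arbitrarily large nilpotence order? Does every nonzero element of $\pi_\ast\Sph$ have a nonzero product with some element of positive degree?
\end{question}

\end{document}
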